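\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defini}[teo]{Definition}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\bs}{\backslash}

\title[Homogeneous subspaces of analytic subsets of $\Gamma\bs X$]{The geometric Andr\'e--Oort and Zilber--Pink theorems hold for real analytic subsets of $\Gamma\bs X$}
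\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove geometric Andr\'e--Oort and Zilber--Pink theorems for definable real analytic subsets of an arbitrary arithmetic quotient. The homogeneous subspaces that we allow include closed geodesics and compact flats, for which there is no equidistribution theorem. We also show that, in the real analytic Zariski topology, recurrent orbits of groups generated by $\RR$--split one-parameter subgroups have homogeneous closures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask how an analytic subset $V$ of an arithmetic locally symmetric space can meet the homogeneous subspaces. Ergodic theory gives an answer for subspaces that lie in $V$ and come from $\QQ$--groups of type $\cH$, that is, groups whose radical is unipotent and whose $\QQ$--simple factors are non-compact. The work of Ratner \cite{Rat} and Mozes--Shah \cite{MS} was applied to this question by Clozel and Ullmo \cite{CU}. Daw, Gorodnik and Ullmo \cite{DGU} then dealt with escape of mass, by proving that the homogeneous measures form a compact set on the maximal Satake compactification. Using their construction, Richard and Ullmo \cite{RU} showed that, if $V$ is definable in an o-minimal structure, the subspaces of type $\cH$ in $V$ are accounted for by finitely many groups. This is the geometric Andr\'e--Oort theorem for arithmetic quotients.

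That approach has two limitations. First, it excludes tori. The measures on closed geodesics of a compact hyperbolic manifold are dense among all invariant probability measures \cite{Sig}, so the compactness theorem is false once tori are admitted. Orbit closures of diagonalizable groups can fail to be homogeneous in higher rank too \cite{Mau}. Second, it says nothing about subspaces that meet $V$ in unexpectedly large dimension without lying in it. These are the subject of the Zilber--Pink conjecture, whose geometric part is known for Shimura varieties and period maps \cite{DR,BKU}, by proofs that use a complex algebraic structure.

The purpose of this paper is to remove both limitations. We use holonomy in place of equidistribution, and the proofs do not depend on Ratner's theorems.

\subsection*{Formulating the main result}

Let ${\bf G}\subset{\bf SL}_N$ be a semisimple $\QQ$--group, let $G={\bf G}(\RR)^\circ$, and let $\Gamma\subset{\bf G}(\QQ)\cap G$ be an arithmetic lattice. Let $K$ be any compact subgroup of $G$, put $X=G/K$ and $S=\Gamma\bs X$, and let $\pi:X\to S$ be the projection. We assume that $\Gamma$ acts freely on $X$. This is automatic if $K$ is trivial, and it always holds for a subgroup of finite index.

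We say that a closed connected subgroup $H$ of $G$ is \emph{of type $\cS$} if $\Gamma\cap H$ is a lattice in $H$ and has the same Zariski closure as $H$. The group $H$ need not be algebraic. A \emph{homogeneous subspace} of $S$ is a set $\pi(Hx)$, with $H$ of type $\cS$ and $x\in X$.

If $\bf H$ is of type $\cH$, then ${\bf H}(\RR)^\circ$ is of type $\cS$ by \cite{BHC,Bor66}. If $K$ is maximal, every closed totally geodesic submanifold of finite volume is a homogeneous subspace (Lemma \ref{geodesic}). In particular, this applies to closed geodesics and to compact flats of any dimension.

Fix an open set $\Omega_0\subset G$, definable in $\RR_{\rm an,exp}$, such that $\Gamma\Omega_0=G$. The usual choice is a finite union of translates of Siegel sets. A subset of $S$, or a function on $S$, is \emph{definable} if its pullback to $\Omega_0$ is definable. If $S$ is compact, we take $\Omega_0$ bounded, and then all closed analytic subsets and all analytic functions are definable. Throughout, analytic means real analytic.

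\begin{teo}\label{AO}
Let $V$ be a definable closed analytic subset of $S$. There is a finite set $\cL$ of subgroups of type $\cS$ with the following property. If $\pi(Hx)$ is a homogeneous subspace contained in $V$, then there exist $\gamma\in\Gamma$ and $L\in\cL$ such that
\[
\gamma H\gamma^{-1}\subset L\qquad\text{and}\qquad \pi(Hx)\subset\pi(L\gamma x)\subset V.
\]
\end{teo}

The special points of a Shimura variety come from compact maximal tori. For groups such as $\SL_n(\RR)$ with $n\geq3$, no maximal torus is compact, and the corresponding subspaces are flats of positive dimension. For these groups, Theorem \ref{AO} therefore covers the analogues of special points as well.

\subsection*{Unlikely intersections}

For $H$ of type $\cS$, let $Z_{H,x}$ be the manifold $(\Gamma\cap H)\bs Hx$, which maps onto $\pi(Hx)$. By a \emph{subvariety} of $Z_{H,x}$ we mean an analytic map $U\to Z_{H,x}$ from a connected analytic manifold. We write $\dim U$ for the generic rank of this map, and we define the \emph{defect} of $U$ by
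\[
\delta(U)=\dim Hx-\dim U.
\]

\begin{defini}\label{essential}
A subvariety $U$ of $Z_{H,x}$ is essential if
\begin{enumerate}
\item[(a)] the image of $\pi_1(U)$ in $\Gamma\cap H$ has the same Zariski closure as $H$, and
\item[(b)] no non-zero closed $H$--invariant $1$--form on $Hx$ induces an exact form on $U$.
\end{enumerate}
\end{defini}

The space $Z_{H,x}$ is essential in itself. For groups of type $\cH$, (b) follows from (a), because the forms in question are differentials of algebraic homomorphisms to the additive group. In a Shimura variety, every irreducible algebraic subvariety is essential in its weakly special closure, after desingularization and a finite cover (see \cite{Moo}). The next theorem is thus the counterpart of the geometric Zilber--Pink theorem.

\begin{teo}\label{ZP}
Let $V\subset S$ be the zero set of a definable analytic function. There is a finite set $\cL$ of subgroups of type $\cS$ with the following property. Let $U$ be an essential subvariety of some $Z_{H,x}$ whose image in $S$ lies in $V$. Then, after replacing $(H,x)$ with $(\gamma H\gamma^{-1},\gamma x)$ for some $\gamma\in\Gamma$, there exists $L\in\cL$ such that
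\begin{enumerate}
\item[(i)] $H\subset L$, and
\item[(ii)] the preimage of $V$ in $Z_{L,x}$ has codimension at most $\delta(U)$ at the image of every point of a dense open subset of $U$.
\end{enumerate}
If the function is not assumed to be definable, the same holds for those $U$ whose image meets a given compact subset of $S$.
\end{teo}

If $U$ is atypical, meaning that $\dim U>\dim V+\dim Hx-\dim S$, then (ii) forces $Lx\neq X$. If $U$ is optimal, meaning that (i) and (ii) hold for no group of type $\cS$ with $Lx\neq Hx$, then $Hx$ is itself an orbit of one of the groups in $\cL$.

\subsection*{Applications}

We call $\xi\in\fg$ \emph{split} if its eigenvalues are real, and we call $z\in\Gamma\bs G$ \emph{recurrent} for $\xi$ if $z\exp(t_k\xi)\to z$ for some sequence $t_k\to+\infty$. Margulis \cite{Mar} conjectured that orbit closures of groups generated by split elements are homogeneous, apart from exceptions coming from rank one, and \cite{Mau} gives a counterexample. For analytic closures, neither the exceptions nor the counterexamples occur among recurrent orbits.

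\begin{teo}\label{orbits}
Let $H$ be generated by $\exp(\RR\xi_1),\ldots,\exp(\RR\xi_d)$, where the $\xi_j\in\fg$ are split, and let $z=\Gamma g\in\Gamma\bs G$.
\begin{enumerate}
\item[(i)] Suppose that $z$ is recurrent for each $\xi_j$. Then there is a group $L$ of type $\cS$, with $gH\subset Lg$, such that every analytic germ at $z$ that vanishes on $zH$ vanishes on $\Gamma\bs\Gamma Lg$.
\item[(ii)] Suppose that $\Gamma\bs G$ is compact, and let $z$ be arbitrary. Then there is a group $L$ of type $\cS$, with $gH\subset Lg$, such that every analytic function on $\Gamma\bs G$ that vanishes on $zH$ vanishes on $\Gamma\bs\Gamma Lg$.
\end{enumerate}
\end{teo}

The hypothesis in (i) holds almost everywhere for any $H$--invariant probability measure. Our second application needs no condition at infinity, so it applies to Maass forms.

\begin{cor}\label{prime}
Let $p$ be prime and let $A$ be the group of positive diagonal matrices in $\SL_p(\RR)$. A non-zero analytic function on $\SL_p(\ZZ)\bs\SL_p(\RR)$ vanishes identically on only finitely many compact $A$--orbits.
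\end{cor}

\subsection*{Hypotheses and earlier work}

Analyticity is needed in Theorem \ref{AO}: the complement of a small disc in a compact hyperbolic surface contains infinitely many closed geodesics. A condition at infinity is also needed: in a cusp of a hyperbolic $3$--manifold, one can take closed horocycles of distinct slopes at heights tending to infinity. Theorem \ref{ZP} fails for inessential subvarieties, since a CM point of a modular curve lies on infinitely many closed geodesics.

Our results are empty when $H$ is trivial. They therefore do not touch the arithmetic part of the Zilber--Pink conjecture, for which see, for instance, \cite{Pap}. They also say nothing about topological closures.

Several ideas below have antecedents. Zeghib \cite{Z1,Z2} studied rectifiable and subanalytic invariant sets of algebraic Anosov flows. For geodesics in compact spaces of rank one, our results are close to his, and the volume argument in Section \ref{compactcase} is his. The passage from invariance of jets to local symmetries goes back to Gromov \cite{Gr}. Zariski density of monodromy drives the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}, from which Baldi and Urbanik \cite{BU} derived finiteness theorems for algebraic varieties by considering all leaves of a given shape at once. Lemma \ref{chain} and the Jacobian construction in Step 2 of Section \ref{mainproof} follow Tougeron \cite{Tou}.

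\subsection*{Organisation of the paper}

Section \ref{prelim} establishes the properties of groups of type $\cS$ and reduces the main results to the case of $\Gamma\bs G$. Section \ref{fprelim} introduces a foliation that has the homogeneous subspaces among its leaves. Section \ref{tools} contains three tools: a theorem on the holonomy of this foliation, a chain condition, and a Wronskian lemma. Section \ref{proofs} contains the proofs of the results above.

\section{Preliminaries}\label{prelim}

\subsection{Lie subgroups}\label{lie}

Lie algebras are denoted by the corresponding fraktur letters. A Lie subgroup need not be closed, and it carries its own topology. Any family of connected Lie subgroups generates a connected Lie subgroup, whose Lie algebra is generated by theirs.

Let $L$ be a connected Lie subgroup of a real linear algebraic group. Its Zariski closure $\bf L$ is connected and normalizes $\fl$, and the Lie algebra of ${\bf L}(\RR)$ has derived algebra $[\fl,\fl]$ (see \cite[Corollary 7.9]{Bor}).

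If $H\subset G$ is closed and $\Gamma\cap H$ is a lattice in $H$, then $(\Gamma\cap H)\bs H\to\Gamma\bs G$ is proper \cite[Theorem 1.13]{Rag}. Hence $\Gamma\bs\Gamma Hg$ is a closed analytic submanifold, which we identify with $Z_{H,g}$.

\subsection{Definability}

A definable set has finitely many connected components and a well-defined dimension. In $\RR_{\rm an,exp}$, it can be partitioned into finitely many analytic cells \cite{DM}. Each cell is a connected analytic manifold.

\subsection{Split elements}

A split element of $\fg$ has real eigenvalues in every real algebraic representation of $\bf G$.

\begin{lem}\label{recurrence}
Let $a$ be an endomorphism, with real eigenvalues, of a finite-dimensional real vector space. If a subspace $E$ satisfies $\exp(t_ka)E\to E$ for some sequence $t_k\to+\infty$, then $aE\subset E$.
\end{lem}

\begin{proof}
Passing to an exterior power, we may assume that $E=\RR v$. The vector $\exp(ta)v$ is a finite sum of terms $e^{\lambda t}t^jv_{\lambda,j}$ with $\lambda\in\RR$. Hence, as $t\to+\infty$, the line $\exp(ta)E$ converges to the line spanned by the dominant term. This limit is invariant under the flow, and by hypothesis it is $E$.
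\end{proof}

\subsection{Groups of type $\cS$}

The following criterion is the place where arithmeticity enters the proofs of the main theorems.

\begin{prop}\label{criterion}
Let $L$ be a connected Lie subgroup of $G$ and put $\Lambda=\Gamma\cap L$. Then $L$ is of type $\cS$ if and only if $\Lambda$ and $L$ have the same Zariski closure and no non-zero continuous homomorphism $L\to\RR$ vanishes on $\Lambda$.
\end{prop}

\begin{proof}
The conditions are necessary because $\RR$ has no finite invariant measure. Conversely, suppose that they hold. The Zariski closure $\bf L$ of $L$ is then defined over $\QQ$. Let $\bf D$ be its derived group and let $q:{\bf L}\to{\bf L}/{\bf D}$ be the quotient map. By Section \ref{lie}, $L$ contains ${\bf D}(\RR)^\circ$. Put $D=L\cap{\bf D}(\RR)$.

The group $q(\Lambda)$ lies in an arithmetic subgroup, so it is discrete in $({\bf L}/{\bf D})(\RR)$, and hence in $L/D$. The quotient of $L/D$ by $q(\Lambda)$ is a connected abelian Lie group with no non-zero homomorphism to $\RR$, so it is compact. Thus $q(L)$ is the product of a discrete subgroup and a compact set, and so it is closed. Its preimage $L\,{\bf D}(\RR)$ is a closed subgroup in which $L$ has finite index. Hence $L$ is the identity component of this subgroup, and is closed.

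By \cite{BHC}, $\Lambda\cap D$ is a lattice in $D$. Since the image of $\Lambda$ is a lattice in $L/D$, the group $\Lambda$ is a lattice in $L$ (see \cite[Lemma 1.6]{Rag}).
\end{proof}

\begin{cor}\label{generate}
The group generated by any family of subgroups of type $\cS$ is of type $\cS$.
\end{cor}

\begin{proof}
Both conditions in Proposition \ref{criterion} pass from the members of the family to the group that they generate.
\end{proof}

\begin{lem}\label{geodesic}
Suppose that $K$ is maximal. Let $Y\subset X$ be a complete connected totally geodesic submanifold whose quotient by its stabilizer in $\Gamma$ has finite volume. Then $Y$ is an orbit of a group of type $\cS$.
\end{lem}

\begin{proof}
The stabilizer $G_Y$ of $Y$ in $G$ meets $\Gamma$ in a lattice. It contains the transvections along $Y$, which generate a group acting transitively on $Y$. Among the closed connected subgroups of $G_Y$ that contain these transvections and meet $\Gamma$ in a lattice, choose one, $L$, of least dimension.

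By Chevalley's theorem, the Zariski closure of $\Gamma\cap L$ is the stabilizer of a line $\ell$ in some representation. Let $\xi\in\fl$ be split. By Poincar\'e recurrence on $L/(\Gamma\cap L)$ and Lemma \ref{recurrence}, the group $\exp(\RR\xi)$ fixes $l\ell$ for almost all $l\in L$, and hence for all $l$. Therefore the stabilizer $L_1$ of $\ell$ in $L$ contains the transvections along $Y$. It also contains $\Gamma\cap L$, so $L_1^\circ$ meets $\Gamma$ in a lattice. By minimality $L_1=L$, and so $L$ is of type $\cS$.
\end{proof}

\subsection{Passing to $\Gamma\bs G$}\label{reduction}

Let $x=gK$ and let $H_x$ be the stabilizer of $x$ in $H$, which is compact. Then $Z_{H,g}\to Z_{H,x}$ is a principal $H_x$--bundle.

\begin{lem}\label{lift}
Let $U$ be an essential subvariety of $Z_{H,x}$, and let $U'$ be a connected component of the pullback of this bundle to $U$. Then $U'$ is an essential subvariety of $Z_{H,g}$, and $\delta(U')=\delta(U)$.
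\end{lem}

\begin{proof}
The equality of defects is clear. The image of $\pi_1(U')$ has finite index in $\pi_1(U)$, and the Zariski closure of $H$ is connected, so (a) holds.

A closed invariant $1$--form on $Hg$ corresponds to a character $\chi$ of $\fh$. Suppose that it is exact on $U'$. A primitive has a critical point on each fibre of $U'\to U$, since the fibres are compact. Hence $\chi$ vanishes on the Lie algebra of $H_x$, and the form descends to $Hx$. Its periods vanish on a subgroup of finite index in $\pi_1(U)$, so it is exact on $U$. Therefore $\chi=0$.
\end{proof}

The map $U'\to U$ is an open surjection, and local codimensions are unchanged by pullback along the submersion $Lg\to Lx$. It therefore suffices to prove Theorems \ref{AO} and \ref{ZP} for the preimage of $V$ in $\Gamma\bs G$. \emph{From now on, $K$ is trivial.} We write $\widehat V$ for the preimage of $V$ in $G$.

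\section{Further preliminaries}\label{fprelim}

\subsection{The foliation}\label{foliation}

The Lie subalgebras of $\fg$ form a real algebraic subset of a finite union of Grassmannians. Partition this set into finitely many semialgebraic analytic cells, and fix one of them, $T$. We identify $T$, semialgebraically and analytically, with an open subset of some $\RR^e$. For $t\in T$, we write $\fh_t$ for the corresponding subalgebra and $H_t$ for the associated connected Lie subgroup.

The subspaces $g\fh_t\times\{0\}$ define an analytic foliation $\cF$ of $G\times T$, whose leaves are the sets $gH_t\times\{t\}$. We also write $\cF$ for its tangent bundle. The foliation is invariant under left translation by $G$, so it descends to
\[
M=(\Gamma\bs G)\times T.
\]
If $H$ is of type $\cS$ and $\Ad(g^{-1})\fh=\fh_t$, then $Hg\times\{t\}$ is a leaf, and its image in $M$ is $Z_{H,g}\times\{t\}$. There are only finitely many cells. In proving Theorems \ref{AO} and \ref{ZP}, we may therefore consider only the pairs $(H,g)$ that arise in this way from our fixed cell $T$.

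\subsection{First integrals}

Near any $p\in G\times T$, there is an analytic submersion $\varphi$ to a Euclidean space whose fibres are the plaques of $\cF$. We call $\varphi$ a \emph{local quotient}. A \emph{first integral} at $p$ is an analytic germ that factors through $\varphi$. The first integrals form a Noetherian local ring $\cO_p$, with maximal ideal $\fm_p$. Along a leaf, these rings form a locally constant sheaf, so a first integral can be continued along any path in the leaf.

For $\xi\in\fg$, let $\widehat\xi$ be the vector field $(g,t)\mapsto(\xi g,0)$. Its flow is left translation by $\exp(s\xi)$, which preserves $\cF$. Hence $\widehat\xi$ projects to a vector field $\varphi_*\widehat\xi$, and it acts on the rings $\cO_p$ by derivations that commute with continuation.

\subsection{The holonomy representation}\label{rep}

Let $H$ be of type $\cS$, and let $p=(g,t)$ with $\fh_t=\Ad(g^{-1})\fh$. An element of the universal cover $\widetilde H$ is represented by a path $(h_s)_{0\leq s\leq1}$ in $H$ that starts at the identity. Given $\psi\in\cO_p$, continue $\psi$ along the path $(h_sp)$, and pull the result back by left translation by $h_1$. This defines a right action of $\widetilde H$ on $\cO_p$ by ring automorphisms. On each $\cO_p/\fm_p^k$, the action is smooth and has differential $\xi\mapsto\widehat\xi$.

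A loop in $Z_{H,g}$ based at $\Gamma g$ lifts to a path $(h_sg)$ with $h_1\in\Gamma\cap H$. In this way, $\pi_1(Z_{H,g})$ is the preimage of $\Gamma\cap H$ in $\widetilde H$. If we identify germs at $p$ with germs at its image in $M$, then continuation around a loop is the action of the corresponding element of $\widetilde H$.

\begin{lem}\label{graded}
Let $\bf H$ be the Zariski closure of $H$. For each $k$, the space $\cO_p/\fm_p^k$ has an $\widetilde H$--invariant filtration such that the action on the graded space comes from an algebraic representation of $\bf H$.
\end{lem}

\begin{proof}
The quotients $\fm_p^j/\fm_p^{j+1}$ are the symmetric powers of $\fm_p/\fm_p^2$, so it suffices to filter the latter. The functions of $t$ alone give a subspace on which $\widetilde H$ acts trivially. Restriction to $G\times\{t\}$ identifies the quotient with the cotangent space of $G/H_t$ at $gH_t$. This is $(\fg/\fh)^*$ with the coadjoint action, which extends to $\bf H$ because $\bf H$ normalizes $\fh$.
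\end{proof}

The representation itself need not be algebraic, because $\fh_t$ varies with $t$. This is the reason for condition (b) in Definition \ref{essential}.

\section{Main tools}\label{tools}

\subsection{A key result on holonomy}

We keep the notation of Section \ref{rep}.

\begin{teo}\label{holonomy}
Let $U$ be an essential subvariety of $Z_{H,g}$, and let $u\in U$ map to $\Gamma g$. Let $J\subset\cO_p$ be an ideal that is stable under continuation around the image of every loop in $U$ based at $u$. Then $\widehat\xi J\subset J$ for all $\xi\in\fh$.
\end{teo}

\begin{proof}
By Krull's theorem, $J=\bigcap_k(J+\fm_p^k)$. It therefore suffices to show that the image of $J$ in $E=\cO_p/\fm_p^k$ is $\widetilde H$--invariant. Let $r:\widetilde H\to{\rm GL}(E)$ be the representation obtained from the right action by inversion, and let $\widetilde\Lambda\subset\widetilde H$ be the image of $\pi_1(U,u)$. Map $\widetilde H$ to ${\bf H}\times{\rm GL}(E)$ by the covering map and $r$. Let $\bf R$ and ${\bf R}_0$ be the Zariski closures of the images of $\widetilde H$ and $\widetilde\Lambda$. Since ${\bf R}_0$ preserves the image of $J$, it suffices to show that ${\bf R}_0={\bf R}$.

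Let $\bf N$ be the kernel of ${\bf R}\to{\bf H}$. By Lemma \ref{graded}, it is unipotent, and hence connected. By condition (a), ${\bf R}={\bf R}_0{\bf N}$. By Section \ref{lie}, $[\mathfrak r,\mathfrak r]$ is contained in the graph of the differential of $r$, so it meets $\mathfrak n$ trivially. Therefore
\[
[\mathfrak r,\mathfrak n]\subset\mathfrak n\cap[\mathfrak r,\mathfrak r]=0,
\]
and $\bf N$ is central in the connected group $\bf R$. It follows that ${\bf R}_0$ is normal and that ${\bf R}/{\bf R}_0$ is a vector group.

If this vector group were non-trivial, we would obtain a non-zero continuous homomorphism $\chi:\widetilde H\to\RR$ vanishing on $\widetilde\Lambda$. Its differential would be a non-zero closed invariant $1$--form on $Hg$. The periods of this form on $U$ are the values of $\chi$ on $\widetilde\Lambda$, so it would be exact on $U$. This contradicts condition (b).
\end{proof}

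\subsection{The chain condition}

\begin{lem}\label{chain}
Let $f_1,f_2,\ldots$ be definable analytic functions on a definable analytic manifold. Then the sets $Y_i=\{f_1=\cdots=f_i=0\}$ are eventually equal.
\end{lem}

\begin{proof}
We show, by induction on $\dim B$, that the sets $B\cap Y_i$ are eventually equal for every definable subset $B$. We may assume that $B$ is an analytic cell. If every $f_i$ vanishes on $B$, there is nothing to prove. Otherwise some $B\cap Y_i$ is empty or has smaller dimension than $B$, and we apply the inductive hypothesis to it.
\end{proof}

\subsection{The Wronskian lemma}

The following is a form of the classical criterion for linear dependence of functions.

\begin{lem}\label{wronskian}
Let $B$ be a $C^{n+1}$ manifold, let $E$ be a vector space of dimension $n$, and let $\xi\mapsto s_\xi$ be a linear map from $E$ to the $C^n$ maps $B\to\RR^c$. For $0\leq j\leq n$, let $E_j(q)$ be the space of $\xi$ such that the $j$--jet of $s_\xi$ at $q$ is zero. Then, on a dense open subset of $B$, the space $E_n(q)$ is locally constant, and $s_\xi$ vanishes near $q$ for all $\xi\in E_n(q)$.
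\end{lem}

\begin{proof}
Put $E_{-1}=E$. By semicontinuity, the dimensions of $E_{-1},\ldots,E_n$ are locally constant on a dense open set. Work in a connected chart within this set. There are $n+2$ nested spaces, so $E_j=E_{j+1}$ for some $j<n$. The spaces $E_j(q)$ form a $C^1$ subbundle of the trivial bundle with fibre $E$.

Let $\xi(q)$ be a $C^1$ section of this subbundle. For $|\alpha|\leq j$, differentiating the identity $(\partial^\alpha s_{\xi(q)})(q)=0$ gives
\[
(\partial_i\partial^\alpha s_{\xi(q)})(q)+(\partial^\alpha s_{\partial_i\xi(q)})(q)=0.
\]
The first term is zero because $\xi(q)\in E_{j+1}(q)$. Hence $\partial_i\xi(q)\in E_j(q)$, and so $E_j$ is constant on the chart. Since $E_j=E_{j+1}\subset E_0$, we have $s_\xi=0$ on the chart for all $\xi\in E_j$. In particular, $E_j=E_n$.
\end{proof}

\section{The proofs}\label{proofs}

\subsection{Outline}

We regard the homogeneous subspaces, or their essential subvarieties, as subsets of leaves of $\cF$, and we place them all in one tame subset of $M$. After discarding those that can be handled by induction, we may assume that this set is a manifold at their general points. By Theorem \ref{holonomy}, its saturation by leaves is locally invariant under left translation by each of the groups $H$ concerned. The Lie algebra of such symmetries is locally constant, so it takes finitely many values over a definable open set. The groups $H$ that share a value generate one of the groups $L$.

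\subsection{Proof of Theorem \ref{AO}}

Let $B_0$ be the set of $(g,t)\in G\times T$ such that $gH_t\subset\widehat V$. As $V$ is closed and analytic, this condition holds as soon as $g\exp(\xi)\in\widehat V$ for all small $\xi\in\fh_t$. Call a subset of $B_0$ \emph{admissible} if it is $\Gamma$--invariant, is a union of leaves, and has definable intersection with $\Omega_0\times T$. Then $B_0$ is admissible.

Any homogeneous subspace can be written as $Z_{H,g}$ with $g\in\Omega_0$, after conjugating $H$ by an element of $\Gamma$. It therefore suffices to prove the following statement for every admissible set $B$.

\begin{quote}
There is a finite set $\cL$ of groups of type $\cS$ such that, if $H$ is of type $\cS$, $g\in\Omega_0$, $\Ad(g^{-1})\fh=\fh_t$ and $(g,t)\in B$, then $H\subset L$ and $Lg\subset\widehat V$ for some $L\in\cL$.
\end{quote}

We argue by induction on $\dim B$, the empty set being trivial. Put $n=\dim G$. Call $q\in B$ \emph{smooth} if, near $q$, the set $B$ is a $C^{n+1}$ submanifold of dimension $\dim B$. At such a point, let $s_\xi(q)$ be the component of $\widehat\xi(q)$ normal to $B$ in the ambient Euclidean space. Let $\fl_q$ be the space of $\xi\in\fg$ for which the $n$--jet of $s_\xi$ at $q$ is zero. Call a smooth point $q$ \emph{good} if $\fl_{q'}=\fl_q$ for all $q'\in B$ near $q$. At a good point, $\fl_q$ consists precisely of those $\xi$ for which $\widehat\xi$ is tangent to $B$ near $q$, so it is a Lie algebra.

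The set of good points is $\Gamma$--invariant and is definable over $\Omega_0$. Locally, $B=\varphi^{-1}(Y)$ for a local quotient $\varphi$ and some set $Y$, and goodness can be expressed in terms of $Y$ and the fields $\varphi_*\widehat\xi$. Hence goodness is locally constant along leaves. The points of $B$ that are not good therefore form an admissible set. By Lemma \ref{wronskian}, the good points are dense among the smooth points, so this admissible set has smaller dimension than $B$. By induction, we need only consider pairs $(H,g)$ for which $p=(g,t)$ is good.

For such a pair, let $J\subset\cO_p$ be the ideal of first integrals whose restriction to $B$ has zero $n$--jet at $p$. As $B$ is a $\Gamma$--invariant union of leaves, $J$ is stable under continuation around all loops in $Z_{H,g}$. Theorem \ref{holonomy}, with $U=Z_{H,g}$, gives $\widehat\xi J\subset J$ for all $\xi\in\fh$.

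Let $\psi$ be a $C^{n+1}$ function vanishing on $Y$ near $\varphi(p)$, and let $\psi_n$ be its Taylor polynomial of order $n$. Then $\psi_n\circ\varphi\in J$. For $\xi\in\fh$, the field $\varphi_*\widehat\xi$ vanishes at $\varphi(p)$, so it sends $\psi$ and $\psi_n$ to functions with the same $n$--jet. Hence the restriction of $\widehat\xi(\psi\circ\varphi)$ to $B$ has zero $n$--jet at $p$. Applying this to a system of local equations for $Y$, we obtain $\fh\subset\fl_p$.

The good points in $\Omega_0\times T$ form finitely many connected components, and $\fl_p$ is constant on each of them. For each component $C$, let $L_C$ be generated by all the groups $H$ that occur with a point $p\in C$. By Corollary \ref{generate}, $L_C$ is of type $\cS$. Its Lie algebra is contained in $\fl_p$ for every $p=(g,t)\in C$. Hence $lp\in B$, and so $lg\in\widehat V$, for all $l\in L_C$ near the identity. By analytic continuation, $L_Cg\subset\widehat V$. This completes the induction. \qed

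This argument does not use analytic cell decomposition, except for the semialgebraic set of subalgebras. Theorem \ref{AO} therefore holds in every o-minimal expansion of $\RR_{\rm an}$.

\subsection{Proof of Theorem \ref{ZP}}\label{mainproof}

By Section \ref{reduction}, it suffices to prove the following theorem. In the definable case we apply it with $\Omega=\Omega_0$. For the last assertion of Theorem \ref{ZP}, we apply it with a bounded semialgebraic $\Omega$ whose image contains the given compact set.

\begin{teo}\label{technical}
Let $V$ be the zero set of an analytic function $F$ on $\Gamma\bs G$, and let $\Omega\subset G$ be a definable open set on which the pullback of $F$ is definable. There is a finite set $\cL$ of groups of type $\cS$ with the following property. Let $H$ be of type $\cS$, let $g\in\Omega$, and let $\iota:U\to Z_{H,g}$ be an essential subvariety with $\Gamma g\in\iota(U)\subset V$. Then there exists $L\in\cL$ containing $H$ such that, for all $u$ in a dense open subset of $U$, the set $V\cap Z_{L,g}$ contains an analytic submanifold through $\iota(u)$ of dimension at least
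\[
\dim U+\dim L-\dim H.
\]
\end{teo}

Let $\cU$ be the collection of triples $(H,g,U)$ as in the statement for which $\Ad(g^{-1})\fh=\fh_t$ with $t\in T$. We denote such a triple simply by $U$, and we map $U$ to $M$ by $u\mapsto(\iota(u),t)$.

Let $\cA$ be the ring of analytic functions on $M$ whose pullback to $\Omega\times T$ is definable. It contains $F$. The left-invariant vector fields attached to a basis of $\fg$, together with the coordinate fields on $T$, form a frame $D_1,\ldots,D_m$ on $M$. These fields preserve $\cA$.

\subsection*{Step $1$: a prime ideal}

Call a subcollection of $\cU$ \emph{closed} if it consists of all $U$ on which a given set of elements of $\cA$ vanishes. Each $U$ is connected, and a non-empty open subset of it lies over the image of $\Omega$. Hence the vanishing of $f\in\cA$ on $U$ can be tested in $\Omega\times T$. By Lemma \ref{chain}, the closed subcollections satisfy the descending chain condition.

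Suppose that the theorem is false, and let $\cU'$ be a minimal closed subcollection for which no finite set $\cL$ suffices. Let $\fp\subset\cA$ be the ideal of functions that vanish on every $U\in\cU'$. It is a proper ideal containing $F$. If $f\notin\fp$, then, by minimality, a finite set suffices for those $U\in\cU'$ on which $f$ vanishes.

If $ff'\in\fp$, then one of $f$ and $f'$ vanishes on each $U\in\cU'$. It follows that $\fp$ is prime. To reach a contradiction, we will find one function outside $\fp$ such that a finite set also suffices for those $U\in\cU'$ on which this function does not vanish identically.

\subsection*{Step $2$: the manifold $W$}

Choose $k\geq0$ maximal such that there are $f_1,\ldots,f_k\in\fp$ for which, after renumbering the frame,
\[
b=\det(D_if_j)_{1\leq i,j\leq k}\notin\fp.
\]
An empty determinant is $1$. For $i>k$, let $\partial_if$ be the determinant formed by applying $D_1,\ldots,D_k,D_i$ to $f_1,\ldots,f_k,f$. Then $\partial_i$ is an analytic vector field on the whole of $M$. It equals $bD_i$ plus an $\cA$--linear combination of $D_1,\ldots,D_k$. It kills $f_1,\ldots,f_k$ and, by maximality of $k$, it preserves $\fp$.

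The set $W_0=\{f_1=\cdots=f_k=0,\ b\neq0\}$ is an analytic submanifold, and $\partial_{k+1},\ldots,\partial_m$ form a frame on it. Suppose that $q\in W_0$ is a common zero of $\fp$. Since the $\partial_i$ preserve $\fp$, every element of $\fp$ vanishes to infinite order on $W_0$ at $q$. Hence $\fp$ vanishes on the connected component of $q$ in $W_0$.

Let $P_t$ be the orthogonal projection of $\fg$ with kernel $\fh_t$, for a fixed inner product. Using our frame, define $\beta:TM\to\fg\times\RR^e$ by $\beta(\xi,\tau)=(P_t\xi,\tau)$. Its kernel is $\cF$, and its coefficients lie in $\cA$. Choose $r\geq0$ maximal such that the matrix with columns $\beta(\partial_i)$ has an $r\times r$ minor $b'\notin\fp$. Then $bb'\notin\fp$. Put
\[
W=\{q\in M:\ bb'(q)\neq0\ \text{ and }\ f(q)=0\text{ for all }f\in\fp\},
\]
and let $\widehat W$ be its preimage in $G\times T$. The set $W$ is a union of connected components of $W_0\setminus\{b'=0\}$. It has the following properties.
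\begin{enumerate}
\item[(1)] $W$ is an analytic submanifold contained in $V\times T$, with frame $(\partial_i)$.
\item[(2)] The map $TW\to TM/\cF$ has constant rank $r$.
\item[(3)] $\widehat W\cap(\Omega\times T)$ has finitely many connected components.
\end{enumerate}
Property (2) holds because the minors of size $r+1$ lie in $\fp$. Property (3) holds because the set in question is open and closed in a definable set.

Let $\cU''$ consist of those $U\in\cU'$ on which $bb'$ does not vanish identically. For $U\in\cU''$, the set $U^\circ$ on which $bb'\neq0$ is open and dense in $U$, and it maps into $W$. It remains to find a finite set $\cL$ for $\cU''$.

\subsection*{Step $3$: local symmetries}

Let $q\in\widehat W$ and let $\varphi$ be a local quotient at $q$. By (2), $\varphi$ maps a small neighbourhood of $q$ in $\widehat W$ submersively onto an analytic submanifold $Y_q$ of dimension $r$. Let $J_q\subset\cO_q$ be the ideal of first integrals that vanish on $\widehat W$ near $q$. It is the pullback of the ideal of $Y_q$. For $\xi\in\fg$, the following are equivalent:
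\begin{itemize}
\item $\widehat\xi J_q\subset J_q$;
\item $\varphi_*\widehat\xi$ is tangent to $Y_q$ near $\varphi(q)$;
\item $\widehat\xi$ lies in $T\widehat W+\cF$ at all points of $\widehat W$ near $q$.
\end{itemize}
Let $\fl_q$ be the space of such $\xi$. The second description shows that it is a Lie algebra. By (2), $T\widehat W+\cF$ is an analytic vector bundle on $\widehat W$. The third description therefore shows that $\fl_q$ is constant on connected components of $\widehat W$.

\subsection*{Step $4$: continuation along $U$}

The set $U^\circ$ need not be connected, so we have to follow paths that leave $W$. This is possible because the fields $\partial_i$ are defined on all of $M$.

\begin{lem}\label{transport}
Let $U\in\cU''$. Take a path in $U$ with endpoints in $U^\circ$, and lift its image to a path from $q$ to $q'$ in the leaf $Hg\times\{t\}$. Then continuation along this path maps $J_q$ onto $J_{q'}$. Moreover,
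\[
\fl_q=\fl_{q'}\qquad\text{and}\qquad\fh\subset\fl_q.
\]
\end{lem}

\begin{proof}
Lift $U\to M$ to an analytic map $\widetilde\iota:\widetilde U\to Hg\times\{t\}$ on the universal cover, with points $v$ and $v'$ corresponding to the endpoints $q$ and $q'$. Let $\psi\in J_q$. Continuation gives a first integral $\psi_w$ at $\widetilde\iota(w)$ for every $w\in\widetilde U$. For any composition $\partial$ of the fields $\partial_i$, including the empty one, the function
\[
w\longmapsto(\partial\psi_w)(\widetilde\iota(w))
\]
is analytic on $\widetilde U$. A neighbourhood of $v$ maps into $\widehat W$, the germ $\psi$ vanishes on $\widehat W$, and the $\partial_i$ are tangent to $\widehat W$. Hence this function vanishes near $v$, and so it vanishes identically.

Evaluating at $v'$, and using (1), we see that $\psi_{v'}$ vanishes to infinite order on $\widehat W$ at $q'$. Thus $\psi_{v'}\in J_{q'}$. Reversing the path gives the first assertion. Since continuation commutes with every $\widehat\xi$, we obtain $\fl_q=\fl_{q'}$.

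Finally, apply the first assertion to loops. Since $\widehat W$ is $\Gamma$--invariant, $J_q$ satisfies the hypothesis of Theorem \ref{holonomy}. Hence $\fh\subset\fl_q$.
\end{proof}

\subsection*{Step $5$: the groups $L$}

Let $(H,g,U)\in\cU''$. Since $\Gamma g\in\iota(U)$, the set $U^\circ$ is dense and $\Omega$ is open, some point of $U^\circ$ has a lift
\[
q\in(Hg\times\{t\})\cap(\Omega\times T).
\]
Assign to the triple the connected component $C$ of $q$ in $\widehat W\cap(\Omega\times T)$. For each $C$, let $L_C$ be generated by the groups $H$ of all the triples assigned to $C$. By (3) and Corollary \ref{generate}, these groups form a finite set of groups of type $\cS$.

Fix a triple assigned to $C$, and put $L=L_C$. By Step 3 and Lemma \ref{transport}, the Lie algebra $\fl$ of $L$ is contained in $\fl_q$. Let $u\in U^\circ$ be arbitrary. By Lemma \ref{transport} again, $u$ has a lift $q'\in Hg\times\{t\}$ with $\fl\subset\fl_{q'}$.

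Since $H\subset L$, the closed submanifold $Lg\times\{t\}$ is a union of leaves. Near $q'$, it is therefore $\varphi^{-1}(Y')$, where $Y'$ is a submanifold of dimension $\dim L-\dim H$. As $Y'$ is the local $L$--orbit of $\varphi(q')$ and $\fl\subset\fl_{q'}$, we have $Y'\subset Y_{q'}$.

Near $q'$, the map $\widehat W\to Y_{q'}$ is a submersion. Its fibre through $q'$ contains the lifted image of a neighbourhood of $u$, so its fibres have dimension at least $\dim U$. The preimage of $Y'$ is therefore an analytic submanifold through $q'$ of dimension at least $\dim U+\dim L-\dim H$. By (1), it lies in $(\widehat V\cap Lg)\times\{t\}$.

Hence the groups $L_C$ suffice for $\cU''$. This contradicts the choice of $\cU'$ in Step 1, and proves Theorems \ref{technical} and \ref{ZP}. \qed

\subsection{Proof of Theorem \ref{orbits} (i)}

After right translation by $g^{-1}$ and conjugation of $H$, we may assume that $g=1$. Put $E=\Gamma H\subset G$. For $y\in E$, let $I_y$ be the ideal of analytic germs at $y$ that vanish on $E$ near $y$. Writing $D_\xi$ for the left-invariant field attached to $\xi$, put
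\[
\fl(y)=\{\xi\in\fg:\ (D_\xi f)(y)=0\text{ for all }f\in I_y\}.
\]
Let $I=I_1$ and $\fl=\fl(1)$. Then $\fh\subset\fl$, and $\fl(\gamma h)=\Ad(h^{-1})\fl$ for $\gamma\in\Gamma$ and $h\in H$.

Fix $j$. By recurrence, there are $\gamma_k\in\Gamma$ and $t_k\to+\infty$ such that
\begin{equation}\label{return}
\varepsilon_k=\gamma_k\exp(t_k\xi_j)\longrightarrow1.
\end{equation}
Any $f\in I$ defines an element of $I_{\varepsilon_k}$ for large $k$. Hence every limit of the spaces $\fl(\varepsilon_k)=\Ad(\exp(-t_k\xi_j))\fl$ is contained in $\fl$. They have the same dimension as $\fl$, so they converge to $\fl$. By Lemma \ref{recurrence}, $\exp(\RR\xi_j)$ preserves $\fl$. As this holds for all $j$, we have $\fl(y)=\fl$ for all $y\in E$.

It follows that $D_\xi I\subset I$ for all $\xi\in\fl$. Therefore $\fl$ is a Lie algebra and, by Taylor's formula, every element of $I$ vanishes on the exponential of a small ball in $\fl$. Let $L$ be the connected Lie subgroup with Lie algebra $\fl$. It contains $H$, and it remains to show that it is of type $\cS$.

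Choose $\dim G-\dim L$ elements of $I$ whose differentials at $1$ are independent. Their common zeros form a manifold of dimension $\dim L$ near $1$, which must coincide with the exponential of a small ball in $\fl$. So there is a neighbourhood $O$ of $1$ in $G$ such that $E\cap O$ lies in this exponential. Put $\Lambda=\Gamma\cap L$. Then $E\cap O\subset\Lambda H$. Furthermore, in \eqref{return} we have $\gamma_k\in\Lambda$ for large $k$, and $\varepsilon_k\to1$ in the topology of $L$.

Write the Zariski closure $\bf L$ of $\Lambda$ as the stabilizer of a line $\ell$. Then
\[
\exp(-t_k\xi_j)\ell=\varepsilon_k^{-1}\gamma_k\ell=\varepsilon_k^{-1}\ell\longrightarrow\ell.
\]
By Lemma \ref{recurrence}, $H\subset{\bf L}(\RR)$. Hence the equations of $\bf L$ vanish on $E\cap O$, and so they vanish on $L$. Thus $\Lambda$ and $L$ have the same Zariski closure.

Finally, let $\chi:L\to\RR$ be a continuous homomorphism that vanishes on $\Lambda$. Then $t_k\,d\chi(\xi_j)=\chi(\varepsilon_k)\to0$ for each $j$, so $\chi$ vanishes on $H$, and hence on $E\cap O$. Extend the germ of $\chi$ at $1$ to an analytic germ on $G$. This extension lies in $I$, so $\chi=0$. By Proposition \ref{criterion}, $L$ is of type $\cS$. \qed

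\subsection{Proof of Theorem \ref{orbits} (ii)}\label{compactcase}

Let $V$ be the set of common zeros of the analytic functions on $\Gamma\bs G$ that vanish on $zH$. It is $H$--invariant. By Lemma \ref{chain}, it is defined by finitely many of these functions, and hence by the sum of their squares.

We claim that the points that are recurrent for every $\xi_j$ are dense in any definable $H$--invariant set $B$. Put $c=\dim B$, and let $B^\circ$ be the set of points near which $B$ is a $C^1$ submanifold of dimension $c$. The complement of $B^\circ$ in $B$ is definable, invariant, and of smaller dimension. By induction, it suffices to treat $B^\circ$.

Give $\Gamma\bs G$ the metric induced by a left-invariant metric on $G$. Since $\Gamma\bs G$ is compact, the definable set $B^\circ$ has finite $c$--dimensional volume. For $y\in B^\circ$, let $v_y\in\bigwedge^c\fg$ be a unit vector representing its tangent space. Right translation by $\exp(t\xi_j)$ is a diffeomorphism of $B^\circ$, with Jacobian
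\[
a_y(t)=\|\Ad(\exp(-t\xi_j))v_y\|.
\]
Hence $\int_{B^\circ}a_y(t)\,dy$ is independent of $t$. Since $\xi_j$ is split, each function $a_y$ is either identically $1$ or tends to infinity at one end of $\RR$. By Fatou's lemma, the first alternative holds for almost every $y$. The flows therefore preserve the volume of $B^\circ$, and the claim follows from Poincar\'e recurrence.

After replacing $g$ by a $\Gamma$--translate, we may assume that $g\in\Omega_0$. By the claim, there is a sequence $g_i\to g$ in $\Omega_0\cap\widehat V$ such that each $\Gamma g_i$ is recurrent for every $\xi_j$. By part (i) and analytic continuation, there are groups $L_i$ of type $\cS$ with $g_iH\subset L_ig_i\subset\widehat V$.

Apply Theorem \ref{technical} with $U=Z_{L_i,g_i}$. It gives a group $L\supset L_i$, from a finite set, such that $\widehat V$ contains an open subset of $Lg_i$, and hence all of $Lg_i$. After passing to a subsequence, $L$ is independent of $i$. In the limit, $gH\subset Lg\subset\widehat V$. \qed

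\subsection{Proof of Corollary \ref{prime}}

There is a compact subset of $\SL_p(\ZZ)\bs\SL_p(\RR)$ that meets every $A$--orbit \cite{TW}. Choose a bounded semialgebraic open set $\Omega$ whose image contains it. Every compact orbit is then of the form $Z_{H,g}$, with $g\in\Omega$ and $H=gAg^{-1}$. Here $H$ is the identity component of the real points of the norm one torus of a totally real field of degree $p$, and it is of type $\cS$.

Suppose that the given function vanishes on $Z_{H,g}$. By Theorem \ref{technical} and analytic continuation, it vanishes on $Z_{L,g}$ for some $L\supset H$ in a finite set. We show that $L=H$.

The algebra $\fl$ is the sum of $\fh$ and some root spaces. It is therefore algebraic, and it is defined over $\QQ$ because $L$ is of type $\cS$. Index the roots by ordered pairs of distinct embeddings of the field. The set of pairs occurring in $\fl$ is Galois invariant, and it contains $(i,k)$ whenever it contains $(i,j)$ and $(j,k)$ with $i\neq k$. Suppose that it contains a pair $(i,j)$. The Galois group contains a $p$--cycle, and some power of this cycle is a $p$--cycle taking $i$ to $j$. It follows that all pairs occur. Then $L=G$, which is impossible because the function is non-zero.

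Hence only finitely many groups $H$ occur. Since $A$ has finite index in its normalizer, each $H$ accounts for only finitely many cosets $gA$. \qed

\begin{thebibliography}{99}

\bibitem{BKU} G. Baldi, B. Klingler and E. Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).

\bibitem{BU} G. Baldi and D. Urbanik, \emph{Effective atypical intersections and applications to orbit closures}, preprint (2024).

\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, preprint (2021).

\bibitem{Bor66} A. Borel, \emph{Density and maximality of arithmetic subgroups}, J. Reine Angew. Math. 224 (1966).

\bibitem{Bor} A. Borel, \emph{Linear algebraic groups}, second edition, Springer, 1991.

\bibitem{BHC} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962).

\bibitem{CU} L. Clozel and E. Ullmo, \emph{\'Equidistribution de sous-vari\'et\'es sp\'eciales}, Ann. of Math. 161 (2005).

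\bibitem{DGU} C. Daw, A. Gorodnik and E. Ullmo, \emph{The space of homogeneous probability measures on $\overline{\Gamma\bs X}^S_{\rm max}$ is compact}, with an appendix by J. Li, Math. Ann. 386 (2023).

\bibitem{DR} C. Daw and J. Ren, \emph{Applications of the hyperbolic Ax--Schanuel conjecture}, Compos. Math. 154 (2018).

\bibitem{DM} L. van den Dries and C. Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).

\bibitem{Gr} M. Gromov, \emph{Rigid transformations groups}, in G\'eom\'etrie diff\'erentielle (Paris, 1986), Hermann, 1988.

\bibitem{Mar} G. Margulis, \emph{Problems and conjectures in rigidity theory}, in Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000.

\bibitem{Mau} F. Maucourant, \emph{A nonhomogeneous orbit closure of a diagonal subgroup}, Ann. of Math. 171 (2010).

\bibitem{Moo} B. Moonen, \emph{Linearity properties of Shimura varieties, I}, J. Algebraic Geom. 7 (1998).

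\bibitem{MS} S. Mozes and N. Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem{Pap} G. Papas, \emph{The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180 (2026).

\bibitem{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Rat} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

\bibitem{RU} R. Richard and E. Ullmo, \emph{\'Equidistribution de sous-vari\'et\'es faiblement sp\'eciales et o-minimalit\'e: Andr\'e--Oort g\'eom\'etrique}, with an appendix with J. Chen, preprint (2021).

\bibitem{Sig} K. Sigmund, \emph{On the space of invariant measures for hyperbolic flows}, Amer. J. Math. 94 (1972).

\bibitem{TW} G. Tomanov and B. Weiss, \emph{Closed orbits for actions of maximal tori on homogeneous spaces}, Duke Math. J. 119 (2003).

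\bibitem{Tou} J.-C. Tougeron, \emph{Alg\`ebres analytiques topologiquement noeth\'eriennes. Th\'eorie de Khovanskii}, Ann. Inst. Fourier 41 (1991).

\bibitem{Z1} A. Zeghib, \emph{Sur une notion d'autonomie de syst\`emes dynamiques, appliqu\'ee aux ensembles invariants des flots d'Anosov alg\'ebriques}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem{Z2} A. Zeghib, \emph{Subsystems of Anosov systems}, Amer. J. Math. 117 (1995).

\end{thebibliography}

\end{document}
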